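\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\Ahat}{\widehat A}
\newcommand{\spin}{\mathrm{spin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\co}{\colon}
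\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\stsys}{stsys}

\title[Scalar curvature and two-dimensional systoles]{Positive scalar curvature and two-dimensional systoles on simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed simply connected manifold of dimension at least five. We ask how large the minimum of the scalar curvature of $M$ can be, compared with the comass of a class in $H^2(M;\bR)$. Dirac operators give an upper bound, and we prove that it is the exact answer for every real class on a spin manifold and for the Chern class of every spin$^c$ structure. This yields the optimal constant in the stable $2$-systolic inequality for each such spin$^c$ manifold with $b_2=1$. It also settles which simply connected spin$^c$ manifolds have generalized positive scalar curvature in the sense of Botvinnik and Rosenberg. In large dimensions we prove the corresponding result for a whole convex body of classes at once. The proofs combine surgery, Stolz's theorem on $\HP^2$-bundles, and the K\"ahler--Einstein metrics on Fermat hypersurfaces.
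\end{abstract}

\maketitle

\section{Introduction}

\subsection{Twisted scalar curvature}
Gromov and Lawson \cite{GL} and Stolz \cite{St1} proved that a closed simply connected manifold $M$ of dimension $n\ge5$ carries a metric of positive scalar curvature (a \emph{psc-metric}) unless it is spin and its invariant $\alpha(M)\in KO_n$ is nonzero. So on these manifolds the Dirac operator decides whether the scalar curvature can be positive. We show that it also decides \emph{how} positive the scalar curvature can be, when it is measured against a cohomology class of degree two.

Throughout, $m=\lfloor n/2\rfloor$. At each point of a Riemannian $n$-manifold, a $2$-form can be written in a suitable orthonormal coframe as $\omega=\sum_{i=1}^m\lambda_i\,e^{2i-1}\wedge e^{2i}$. We put
\[
|\omega|=\max_i|\lambda_i|,\qquad |\omega|_1=\sum_i|\lambda_i|\le m|\omega|.
\]
The first of these norms is the \emph{comass}. A class $c\in H^2(M;\bZ)$ is \emph{characteristic} if it reduces mod $2$ to $w_2(M)$. It is then the Chern class of a spin$^c$ structure, whose Dirac operator has index
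\[
\chi_M(c)=\big\langle\Ahat(M)\,e^{c/2},[M]\big\rangle .
\]
We use the same formula for real classes, so that $\chi_M$ is a polynomial on $H^2(M;\bR)$. The curvature term in the square of the Dirac operator can be made positive exactly when there are a metric $g$ and a closed form $\omega$ representing $c$ with
\begin{equation}\label{eq:gpsc}
\Scal_g>4\pi|\omega|_1 .
\end{equation}
Following Botvinnik and Rosenberg \cite{BR2}, we then say that $(M,c)$ has \emph{generalized positive scalar curvature}. This forces $\chi_M(c)=0$.

In their work on fibered singularities, Botvinnik and Rosenberg proved the converse for simply connected $M$ and \emph{primitive} $c$ \cite[Theorem 4.3 and Corollary 5.2]{BR1}. In the corrected version of that paper they point out that \eqref{eq:gpsc} passes from $c$ to its divisors, and they deduce that the converse fails for divisible classes \cite[Lemma 4.5 and Proposition 4.7]{BR1}. This leaves open which pairs $(M,c)$ have generalized positive scalar curvature.

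\subsection{Comass and stable systoles}
There is a finer, quantitative problem behind this one. For $a\in H^2(M;\bR)$, let $\|a\|_g$ be the infimum of $\max_M|\omega|$ over the closed forms $\omega$ representing $a$. This norm is dual to the stable area norm on $H_2(M;\bR)$ \cite{Fe}. The \emph{stable $2$-systole} $\stsys_2(g)$ is the least stable norm of a non-torsion integral homology class. We consider the scale-invariant quantities
\[
\Gamma(M,a)=\sup_g\frac{\min\Scal_g}{\|a\|_g}\quad(a\neq0),\qquad
\Gamma(M)=\sup_g\,(\min\Scal_g)\cdot\stsys_2(g)\quad(b_2(M)\ge 1),
\]
where $g$ ranges over all psc-metrics on $M$.

Bounding areas in terms of scalar curvature is a central theme of Gromov's lectures \cite{Gr}. Minimal hypersurfaces give sharp bounds in dimension three \cite{BBEN} and on $S^2\times T^{n-2}$ for $n\le7$ \cite{Zh}. Spin$^c$ Dirac operators give bounds for the stable systole; see Tsiamis \cite{Ts} and the references there. As far as we know, such bounds have been shown to be optimal only in cases where an extremal model metric is at hand, such as a product metric or a K\"ahler--Einstein metric. A general simply connected manifold comes with no such model.

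\medskip
\noindent\textbf{Question.} \emph{What is the value of $\Gamma(M,a)$? More generally, which norms on $H^2(M;\bR)$ bound the comass norm of a metric with a given lower bound on its scalar curvature?}

\subsection{Main results}

\subsubsection{The case of one class}
For a primitive class $x\in H^2(M;\bZ)$ define
\[
\nu(M,x)=\min\{k\ge1 : kx\text{ is characteristic and }\chi_M(kx)\ne0\},
\]
with $\min\emptyset=\infty$.

\begin{thmA}
Let $M$ be a closed simply connected manifold of dimension $n\ge5$ which admits a psc-metric.
\begin{enumerate}
\item If $x\in H^2(M;\bZ)$ is primitive and $w_2(M)$ is either $0$ or the reduction of $x$, then
\[
\Gamma(M,x)=4\pi m\,\nu(M,x),\qquad\text{and}\qquad\nu(M,x)\in\{1,\dots,m+1,\infty\}.
\]
\item If $a\in H^2(M;\bR)$ is not a real multiple of an integral class, then $\Gamma(M,a)=\infty$.
\end{enumerate}
\end{thmA}

Since $\Gamma(M,ta)=\Gamma(M,a)/|t|$, this determines $\Gamma(M,a)$ for every real class when $M$ is spin, and for every nonzero characteristic class in general. The inequality $\le$ in (1) is the usual Lichnerowicz argument. The new statement is the reverse inequality.

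\begin{proof}[Outline]
Surgery in codimension at least three preserves a lower bound for the scalar curvature together with an upper bound for the comass. So the problem depends only on a bordism class. By Stolz's work, a class on which all Dirac indices vanish has representatives with arbitrarily large ratio of scalar curvature to comass. For each $\ell=1,\dots,m+1$, the Fermat hypersurface in $\CP^{m+1}$ of Fano index $\ell$ has a K\"ahler--Einstein metric with ratio $4\pi m\ell$. Its Dirac indices vanish for $|k|<\ell$ and equal $1$ for $k=\ell$. Thus these indices form a unitriangular matrix, and we can cancel all the indices of $M$, over $\bZ$, using only the hypersurfaces with $\ell\ge\nu(M,x)$.
\end{proof}

\begin{corollary}\label{cor:sys}
Let $M$ be a closed simply connected spin$^c$ manifold of dimension $n\ge5$ which admits a psc-metric.
\begin{enumerate}
\item If $H^2(M;\bZ)=\bZ x$, then $\Gamma(M)=4\pi m\,\nu(M,x)$.
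\item If $b_2(M)\ge1$, then $\Gamma(M)$ is finite if and only if the polynomial $\chi_M$ is nonzero.
\end{enumerate}
\end{corollary}

Theorem A also completes the classification begun in \cite{BR1,BR2}. (For $c=0$, condition \eqref{eq:gpsc} just asks for a psc-metric.)

\begin{thmB}
Let $M$ be a closed simply connected manifold of dimension $n\ge5$, and let $c=kx$ be a characteristic class, with $x$ primitive and $k\ge1$. Then $(M,c)$ has generalized positive scalar curvature if and only if
\[
\chi_M(jx)=0\quad\text{for all }1\le j\le k\text{ with }j\equiv k\bmod2,
\]
and, when $k$ is even, $\alpha(M)=0$.
\end{thmB}

\subsubsection{The case of several classes}
In dimension three, Kronheimer and Mrowka \cite{KM} used monopoles to relate scalar curvature to a norm on $H^2$. In high dimensions, Dirac indices play this role.

\begin{thmC}
Let $\Lambda$ be a lattice of positive rank, and let $\cB\subset\Lambda\otimes\bR$ be a nonempty compact convex set with $\cB=-\cB$. There is an integer $n_0$ with the following property. If $M$ is a closed simply connected manifold of dimension $n\ge n_0$ with $H^2(M;\bZ)=\Lambda$, then these conditions are equivalent:
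\begin{enumerate}
\item[(i)] there is a metric $g$ with $\min\Scal_g>4\pi m\|a\|_g$ for all $a\in\cB$;
\item[(ii)] $M$ admits a psc-metric, and $\chi_M(c)=0$ for every characteristic class $c\in\cB$.
\end{enumerate}
\end{thmC}

\begin{proof}[Outline]
We cancel the values of $\chi_M$ on a cube of side about $\sqrt m$ using products of a Fermat hypersurface with a manifold of small dimension. The remaining polynomial is a sum of polynomials vanishing on wide slabs. Each of these comes from projective bundles with large fibers, a higher-rank version of the $\CP^2$-bundles of \cite[\S5]{BR1}.
\end{proof}

\begin{remark}
We do not determine $\Gamma(M,x)$ when $x$ is primitive and $w_2(M)$ is neither $0$ nor $x$. We also do not know whether Theorem C holds with $n_0=5$ for every $\cB$.
\end{remark}

\subsection{Plan of the paper}
Section \ref{sec:one} proves Theorems A and B and Corollary \ref{cor:sys}, and gives examples. Section \ref{sec:several} proves Theorem C. Both rely on a bordism theorem, proved in Section \ref{sec:surgery}, and on a description of the kernel of the index, proved in Section \ref{sec:HP2}.

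\section{The case of one class}\label{sec:one}

\subsection{Some definitions}
We set up the notation for any number of classes, as it is needed again later. Let $\Lambda$ be a lattice of rank $r\ge1$, and put $\Lambda_\bR=\Lambda\otimes\bR$, $\Lambda^*=\Hom(\Lambda,\bZ)$ and $T=\Hom(\Lambda,S^1)$.

A \emph{$\Lambda$-manifold} is a closed oriented manifold $X$, possibly disconnected, with a principal $T$-bundle. Each $c\in\Lambda$ is a character of $T$ and so defines a line bundle $L_c$. The homomorphism $\varphi\co\Lambda\to H^2(X;\bZ)$, $\varphi(c)=c_1(L_c)$, determines the $T$-bundle up to isomorphism, and every homomorphism occurs. A connection gives Chern forms $\omega_c$, which we extend linearly to closed forms $\omega_a$ for $a\in\Lambda_\bR$. Every linear family of closed forms representing the classes $\varphi(a)$ arises in this way. The product of two $\Lambda$-manifolds is a $\Lambda$-manifold, with the sum of the two homomorphisms.

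Fix a compact convex set $\cB=-\cB\subset\Lambda_\bR$ with nonempty interior, and put $\rho(v)=\max_{\cB}|v|$ for $v\in\Lambda^*$.

\begin{definition}
Let $\kappa\geq0$. A $\Lambda$-manifold is \emph{$\kappa$-positive} if it has a metric $g$ and a connection such that $\Scal_g>\kappa$ and $|\omega_a|<1$ everywhere, for all $a\in\cB$.
\end{definition}

\subsection{Bordism theory}
We use two kinds of bordism groups. The first is the oriented bordism group $\Omega^{\SO}_n(BT)$ of $\Lambda$-manifolds. For the second, let $c_0\in\Lambda$ be zero or primitive; every class in $\Lambda/2\Lambda$ has such a representative. Let $\Omega_n(\Lambda,c_0)$ be the bordism group of $\Lambda$-manifolds $X$ with a spin structure on $TX\oplus L_{c_0}$. Such a structure exists if and only if $\varphi(c_0)$ is characteristic. All these groups are finitely generated. In each of them, the classes with a $\kappa$-positive representative form a subgroup, denoted $\cP_n(\kappa)$.

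We call a representative $M$ \emph{tight} if it is connected and simply connected and, in addition,
\begin{itemize}
\item the map $H_2(M;\bZ)\to\Lambda^*$ dual to $\varphi$ is onto, in the case of $\Omega_n(\Lambda,c_0)$;
\item the map $H_2(M;\bZ)\to\bZ/2\oplus\Lambda^*$ given by $w_2$ and $\varphi$ is onto, in the oriented case.
\end{itemize}

\begin{theorem}[Bordism theorem]\label{thm:bordism}
If $n\ge5$, $M$ is tight and $[M]\in\cP_n(\kappa)$, then $M$ is $\kappa$-positive.
\end{theorem}

For a $\Lambda$-manifold $X$ we write $\chi_X(a)=\langle\Ahat(X)e^{\varphi(a)/2},[X]\rangle$, $a\in\Lambda_\bR$. This polynomial is a bordism invariant, is multiplicative under products, and vanishes in odd dimensions. Put $S=c_0+2\Lambda$. Let $\cA_m$ be the group of polynomials $f$ on $\Lambda_\bR$ such that
\[
\deg f\le m,\qquad f(-a)=(-1)^mf(a),\qquad f(S)\subset\bZ.
\]
By the index theorem, $\chi_\xi\in\cA_m$ for every $\xi\in\Omega_{2m}(\Lambda,c_0)$. If $c_0=0$, then $\xi$ also has an $\alpha$-invariant, which vanishes on $\cP_n(0)$ by \cite{Hi}.

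\begin{theorem}\label{thm:kernel}
Let $\xi\in\Omega_n(\Lambda,c_0)$ satisfy $\chi_\xi=0$, and also $\alpha(\xi)=0$ if $c_0=0$. Then $\xi\in\cP_n(\kappa)$ for every $\kappa$.
\end{theorem}

These two theorems are proved in Sections \ref{sec:surgery} and \ref{sec:HP2}.

\subsection{Obstruction theory}
The following is standard.

\begin{lemma}\label{lem:dirac}
Let $(M,g)$ be closed and oriented, and let $c$ be characteristic. If $\Scal_g>4\pi|\omega|_1$ for a closed form $\omega$ representing $c$, then $\chi_M(c)=0$. In particular, $\chi_M(c)\ne0$ implies $\min\Scal_g\le4\pi m\|c\|_g$.
\end{lemma}

\begin{proof}
Give the determinant line bundle of the spin$^c$ structure a connection with curvature $-2\pi i\omega$. Then $D^2=\nabla^*\nabla+\frac14\Scal_g-\pi i\,\omega\cdot{}$ by \cite[Appendix D]{LM}. Clifford multiplication by $i\omega$ is Hermitian, with eigenvalues of the form $\sum\pm\lambda_j$. So $D$ is invertible and its index vanishes. The last statement follows from $|\omega|_1\le m|\omega|$.
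\end{proof}

\subsection{Fermat hypersurfaces}
For $p\ge1$ and $1\le\ell\le p+1$, let
\[
F_{p,\ell}=\{z_0^{d}+\dots+z_{p+1}^{d}=0\}\subset\CP^{p+1},\qquad d=p+2-\ell,
\]
and let $h$ be the hyperplane class. Then $c_1(F_{p,\ell})=\ell h$. We use the fact that \emph{each of these Fano hypersurfaces has a K\"ahler--Einstein metric}. For $d\le2$ they are homogeneous. For $d\ge3$ this is a theorem of Tian \cite{Ti}; see also Arezzo, Ghigi and Pirola \cite{AGP}.

\begin{lemma}\label{lem:fermat}
The manifold $F=F_{p,\ell}$ has a metric and a closed form $\omega$ representing $h$ with $\Scal=4\pi p\ell$ and $|\omega|=1$. Moreover $\chi_F(\ell h)=1$, and $\chi_F(kh)=0$ if $|k|<\ell$ and $k\equiv\ell\bmod2$.
\end{lemma}

\begin{proof}
Scale the K\"ahler--Einstein metric so that its K\"ahler form $\omega$ represents $h$. The Ricci form is then $2\pi\ell\omega$, which gives the first statement. The number $\chi_F(\ell h)$ is the Todd genus, which is $1$ by Kodaira vanishing. For $|k|<\ell$ we have $4\pi|k\omega|_1=4\pi p|k|<\Scal$, so Lemma \ref{lem:dirac} applies.
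\end{proof}

For $0\ne v\in\Lambda^*$, let $F_{p,\ell}(v)$ be the $\Lambda$-manifold $F_{p,\ell}$ with $\varphi(c)=v(c)h$. It defines a class in $\Omega_{2p}(\Lambda,c_0)$ whenever $v(c_0)\equiv\ell\bmod2$.

\begin{lemma}\label{lem:product}
For every $\Lambda$-manifold $Y$, the product $F_{p,\ell}(v)\times Y$ is $\kappa$-positive for all $\kappa<4\pi p\ell/\rho(v)$.
\end{lemma}

\begin{proof}
Multiply the metric of Lemma \ref{lem:fermat} by a constant $H$ slightly larger than $\rho(v)$. The forms $v(a)\omega$, $a\in\cB$, then have comass at most $\rho(v)/H<1$, and the scalar curvature is $4\pi p\ell/H>\kappa$. Choose any metric and connection on $Y$, and scale this metric up. The scalar curvature of $Y$ and the comass of its forms tend uniformly to zero, so both strict inequalities hold on the product.
\end{proof}

\subsection{Proof of Theorem A}
\begin{proof}[Proof of \textup{(1)}]
Write $\nu=\nu(M,x)$. Lemma \ref{lem:dirac}, applied to $c=\nu x$ when $\nu<\infty$, gives $\Gamma(M,x)\le4\pi m\nu$.

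For the converse, take $\Lambda=\bZ x$ and $\cB=[-x,x]$, and define $v$ by $v(x)=1$. Let $c_0=\epsilon x$, where $\epsilon\in\{0,1\}$ is chosen so that $c_0$ is characteristic. Since $x$ is primitive, $M$ is a tight representative of a class in $\Omega_n(\Lambda,c_0)$. By Theorem \ref{thm:bordism}, it suffices to prove that $[M]\in\cP_n(\kappa)$ for every $\kappa<4\pi m\nu$.

Put $f(k)=\chi_M(kx)$. Then $f(k)=0$ whenever $k\equiv\epsilon\bmod2$ and $|k|<\nu$. For $k>0$ this is the definition of $\nu$, for $k<0$ it follows by parity, and for $k=0$ it holds because $M$ has a psc-metric. For the same reason $\alpha(M)=0$ if $\epsilon=0$. If $f=0$, then Theorem \ref{thm:kernel} finishes the proof.

Suppose that $f\neq0$, so that $n=2m$. There are at least $m+1$ integers $k\equiv\epsilon\bmod2$ with $|k|\le m+1$, and a polynomial of degree at most $m$ which vanishes at all of them is zero. Hence $\nu\le m+1$. Let $f_\ell$ be the index polynomial of $F_{m,\ell}(v)$. For $\ell=\nu,\nu+2,\dots$ up to $m+1$, define integers $n_\ell$ recursively by
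\[
n_\ell=f(\ell)-\sum_{\nu\le j<\ell}n_jf_j(\ell),
\]
where $j$ has the parity of $\epsilon$. By Lemma \ref{lem:fermat} and parity, $f-\sum n_\ell f_\ell$ vanishes at every $k\equiv\epsilon\bmod2$ with $|k|\le m+1$. It is therefore zero. The class
\[
\xi=[M]-\sum_{\ell\ge\nu}n_\ell\,[F_{m,\ell}(v)]
\]
thus has $\chi_\xi=0$. If $\epsilon=0$ it also has $\alpha(\xi)=0$, since every manifold occurring in it has a psc-metric. So $\xi\in\cP_n(\kappa)$ by Theorem \ref{thm:kernel}. Each $[F_{m,\ell}(v)]$ with $\ell\ge\nu$ lies in $\cP_n(\kappa)$ by Lemma \ref{lem:product}, with $Y$ a point. Hence $[M]\in\cP_n(\kappa)$.
\end{proof}

\begin{proof}[Proof of \textup{(2)}]
The group of periods of $a$ is a free abelian subgroup of $\bR$ of rank $r\ge2$. Take $\Lambda=\bZ^r$ and $\cB=[-1,1]^r$. Consider the finitely many groups $\Omega^{\SO}_n(BT)$ and $\Omega_n(\Lambda,c_0)$, $c_0\in\{0,1\}^r$. In each, the subgroup of classes with a psc representative is finitely generated. After rescaling, a psc $\Lambda$-manifold is $\kappa$-positive for some $\kappa>0$. So there is one $\kappa_0>0$ such that all these subgroups are contained in the corresponding $\cP_n(\kappa_0)$.

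Given $\varepsilon>0$, the group of periods has a basis $t_1,\dots,t_r$ with $|t_i|<\varepsilon$. To find one, apply the Euclidean algorithm to the first two vectors of any basis, and reduce the other vectors modulo the first. Write $a=\sum t_ix_i$, where the $x_i$ are integral classes and $(x_1,\dots,x_r)\co H_2(M;\bZ)\to\bZ^r$ is onto. These classes make $M$ a $\Lambda$-manifold. If $w_2(M)$ vanishes on the kernel of this map, then $M$ is tight for one of the groups $\Omega_n(\Lambda,c_0)$. Otherwise it is tight for $\Omega^{\SO}_n(BT)$. In both cases Theorem \ref{thm:bordism} gives a metric with $\Scal>\kappa_0$ and $\|x_i\|<1$ for all $i$. Thus $\Gamma(M,a)\ge\kappa_0/(r\varepsilon)$, and $\varepsilon$ was arbitrary.
\end{proof}

\subsection{Consequences and examples}
\begin{proof}[Proof of Theorem B]
If $\omega$ represents $kx$ and satisfies \eqref{eq:gpsc}, then $(j/k)\omega$ satisfies \eqref{eq:gpsc} for $0\le j\le k$. Necessity follows from Lemma \ref{lem:dirac} and \cite{Hi}; this is the argument of \cite[Lemma 4.5]{BR1}.

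Conversely, assume the conditions hold. Then $M$ has a psc-metric by \cite{GL,St1}, and $\nu(M,x)>k$. By Theorem A there are a metric $g$ and a closed form $\omega$ representing $x$ with $\min\Scal_g>4\pi mk\max|\omega|$. So $\Scal_g>4\pi|k\omega|_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sys}]
In (1), $w_2(M)$ is $0$ or $x$, and $\stsys_2(g)=1/\|x\|_g$ by duality. So Theorem A applies.

For (2), let $\Lambda=H^2(M;\bZ)$ have rank $r$. Suppose that $\chi_M=0$, and choose $\cB$ to contain a basis of $\Lambda$. By Theorems \ref{thm:bordism} and \ref{thm:kernel}, for every $\kappa$ there is a metric with $\Scal>\kappa$ in which this basis has comass less than $1$. A non-torsion integral homology class pairs to a nonzero integer with some basis vector. So $\stsys_2\ge1$, and $\Gamma(M)=\infty$.

Suppose that $\chi_M\ne0$. By Mahler's transference theorem \cite{Ca}, for any metric $g$ the lattice $\Lambda$ has a basis $x_i$ with $\|x_i\|_g\le C_r/\stsys_2(g)$, where $C_r$ depends only on $r$. As $\deg\chi_M\le m$, there is a characteristic class $c=\sum k_ix_i$ with $0\le k_i\le2m+1$ and $\chi_M(c)\ne0$. Lemma \ref{lem:dirac} now gives $\Gamma(M)\le4\pi m(2m+1)rC_r$.
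\end{proof}

\begin{example}
Let $M$ be a simply connected spin$^c$ $6$-manifold with $H^2(M;\bZ)=\bZ x$. Put $d=\langle x^3,[M]\rangle$ and $p=\langle p_1x,[M]\rangle$, so that $\chi_M(kx)=k(k^2d-p)/48$. If $d=p=0$, then $\Gamma(M)=\infty$. Otherwise
\[
\Gamma(M)=
\begin{cases}
12\pi&\text{if $M$ is not spin and }p\ne d,\\
24\pi&\text{if $M$ is spin and }p\ne4d,\\
36\pi&\text{if $M$ is not spin and }p=d,\\
48\pi&\text{if $M$ is spin and }p=4d.
\end{cases}
\]
\end{example}

\begin{example}
Let $M=S^2\times K3$, and let $x$ be pulled back from a generator of $H^2(S^2;\bZ)$. Then $\chi_M(kx)=\pm k$, so $\Gamma(M,x)=24\pi$. Hence for every $A<12\pi$ there is a metric on $M$ with $\Scal\ge2$ in which every closed oriented surface of nonzero degree over $S^2$ has area greater than $A$. The product of the unit sphere with a Ricci-flat metric gives only $4\pi$. This contrasts with the case of $S^2\times T^4$ treated in \cite{Zh}.
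\end{example}

\begin{example}
Let $M$ be homotopy equivalent to $\CP^m$, $m\ge3$, and suppose that it has a psc-metric. Then $\nu(M,x)=m+1$ if and only if $\chi_M$ has the same $m$ roots as $\chi_{\CP^m}$. The two polynomials have the same leading coefficient, so this happens if and only if the $\Ahat$-classes agree. Thus $\Gamma(M)=\Gamma(\CP^m)=4\pi m(m+1)$ if and only if $M$ has the Pontryagin classes of $\CP^m$.
\end{example}

\begin{remark}
Counting the roots of an index polynomial on a Fano manifold goes back to Kobayashi and Ochiai \cite{KO}. Ricci-positive generators for the kernel of the $\Ahat$-genus in rational spin bordism are constructed in \cite{HH}. Here we need integral generators and an exact curvature constant.
\end{remark}

\section{The case of several classes}\label{sec:several}

Fix a basis $v_1,\dots,v_r$ of $\Lambda^*$ and use it as a system of coordinates. Then $S=\prod_j(\epsilon_j+2\bZ)$, where $\epsilon_j\in\{0,1\}$ and $\epsilon_j\equiv v_j(c_0)\bmod2$.

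\subsection{Integer-valued polynomials}
\begin{lemma}\label{lem:realize}
Let $u$ be a polynomial of degree at most $d$ which takes integer values on $S$. There are a $\Lambda$-manifold $P$ of dimension $2d$ and a class $s\in H^2(P;\bZ)$ such that $\varphi(c_0)+s$ is characteristic and
\[
u(c)=\big\langle\Ahat(P)\,e^{(\varphi(c)+s)/2},[P]\big\rangle .
\]
This also holds for $r=0$, where $u$ is just an integer.
\end{lemma}

\begin{proof}
Put $y_j=(v_j(c)-\epsilon_j)/2$. The products $\prod_j\binom{y_j+d_j}{d_j}$ with $\sum d_j\le d$ form a $\bZ$-basis for the polynomials in question. Using disjoint unions and reversal of orientation, we may assume that $u$ is one of these products. Take
\[
P=\prod_j\CP^{d_j}\times(\CP^1)^{d-\sum d_j},\qquad
\varphi(c)=\sum_jv_j(c)h_j,\qquad s=c_1(P)-\sum_j\epsilon_jh_j,
\]
where $h_j$ is the hyperplane class of $\CP^{d_j}$. Then $\Ahat(P)e^{(\varphi(c)+s)/2}=\Td(P)e^{\sum y_jh_j}$, and the formula follows from the Riemann--Roch theorem.
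\end{proof}

\begin{lemma}\label{lem:divisor}
Let $u$ be a polynomial of degree at most $d+1$ which takes integer values on $S$. There is a class $[D]\in\Omega_{2d}(\Lambda,c_0)$ with $\chi_D(c)=u(c)+(-1)^du(-c)$.
\end{lemma}

\begin{proof}
Take $P$ of dimension $2d+2$ and $s$ from Lemma \ref{lem:realize}, and let $D\subset P$ be an oriented submanifold of codimension two dual to $s$. Then $\varphi(c_0)$ is characteristic on $D$, and
\[
\chi_D(c)=\big\langle\Ahat(P)\,(e^{s/2}-e^{-s/2})\,e^{\varphi(c)/2},[P]\big\rangle=u(c)-(-1)^{d+1}u(-c).\qedhere
\]
\end{proof}

\subsection{Projective bundles}
For $\ell=3$, the bundles in the next proof are of the kind used in \cite[Lemma 5.3]{BR1}.

\begin{lemma}\label{lem:slab}
Let $\ell\ge2$ and $\ell\equiv\epsilon_j\bmod2$. Suppose that $f\in\cA_m$ vanishes at all points of $S$ with $|v_j|<\ell$. Then $f=\chi_\xi$ for a class $\xi\in\Omega_{2m}(\Lambda,c_0)$ which lies in $\cP_{2m}(\kappa)$ for every $\kappa<4\pi\ell(\ell-1)/\rho(v_j)$.
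\end{lemma}

\begin{proof}
Write $c=(k,c')$, where $k=v_j(c)$ and $c'$ consists of the other coordinates. The polynomial $f$ vanishes on $\ell-1$ hyperplanes $k=\mathrm{const}$, so it is divisible by a polynomial of degree $\ell-1$ in $k$. If $\ell-1>m$, then $f=0$. We argue by downward induction on $\ell$.

The polynomial $u(c')=f(\ell,c')$ is integer-valued and has degree at most $m-\ell+1$. Lemma \ref{lem:realize} realizes it by a manifold $P$ of dimension $2(m-\ell+1)$, with a homomorphism $\varphi'$ and a class $s$. Let $V\to P$ be the sum of the trivial bundle $\bC^{\ell-1}$ and a line bundle with Chern class $-s$. Let $\pi\co E=\bP(V)\to P$ be its bundle of lines, and put
\[
\zeta=c_1(\cO(1)),\qquad\varphi(c)=k\zeta+\pi^*\varphi'(c').
\]
The vertical tangent bundle $T_\pi$ has $c_1(T_\pi)=\ell\zeta-\pi^*s$. So $\varphi(c_0)$ is characteristic on $E$, and
\[
\chi_E(k,c')=\Big\langle\Ahat(P)\,e^{(\varphi'(c')+s)/2}\,\pi_*\big(\Td(T_\pi)\,e^{(k-\ell)\zeta/2}\big),[P]\Big\rangle .
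\]
By the Riemann--Roch theorem for projective bundles, $\pi_*(\Td(T_\pi)e^{i\zeta})$ equals $1$ for $i=0$ and vanishes for integers $-\ell<i<0$. Hence $f-\chi_E$ vanishes on $S$ for $|k|<\ell$ and for $k=\ell$, and by parity for $k=-\ell$. The inductive hypothesis, with $\ell+2$ in place of $\ell$, applies to $f-\chi_E$.

It remains to see that $E$ is $\kappa$-positive. Choose a unitary connection on $V$, and give $E$ the associated submersion metric. On the fibers $\CP^{\ell-1}=F_{\ell-1,\ell}$ use the Fubini--Study metric, scaled as in Lemma \ref{lem:product}. The Chern form of $\cO(1)$ is the sum of the fiberwise Fubini--Study form and a horizontal form. Now scale up the metric on $P$. The scalar curvature of $E$ tends to that of the fibers, and the comass of each fixed horizontal form tends to zero. The estimates of Lemma \ref{lem:product} therefore hold on $E$.
\end{proof}

\subsection{Proof of Theorem C}
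Condition (i) implies (ii) by Lemma \ref{lem:dirac} and the fact that $0\in\cB$. Assume (ii). We may enlarge $\cB$ slightly, without adding points of $\Lambda$, so that it has nonempty interior. Put $\rho=\max_j\rho(v_j)$. By Theorem \ref{thm:bordism}, it is enough to show that $[M]\in\cP_n(4\pi m)$ in a bordism group for which $M$ is tight.

\smallskip
\emph{Suppose that $M$ is not spin$^c$.} Then $w_2(M)$ is nonzero on the torsion subgroup of $H_2(M;\bZ)$, so $M$ is tight for $\Omega^{\SO}_n(BT)$. The $\Omega^{\SO}_*$-module $\Omega^{\SO}_*(BT)$ is free on the products $\prod_j\CP^{d_j}$ with $\varphi(c)=\sum v_j(c)h_j$; see \cite{CF}. So $[M]$ is a sum of classes $[N\times\prod_j\CP^{d_j}]$. If $\dim N>0$, we may take $N$ to have a psc-metric by \cite{GL}. Shrinking $N$ and enlarging the other factors shows that this class lies in every $\cP_n(\kappa)$. If $\dim N=0$, then $n=2m$ and some $d_j\ge m/r$. The class then lies in $\cP_n(4\pi m)$ by Lemma \ref{lem:product}, provided that $m>r^2\rho$.

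\smallskip
\emph{Suppose that $M$ is spin$^c$.} Then $M$ is tight for $\Omega_n(\Lambda,c_0)$, where $c_0$ is a suitable characteristic class. For odd $n$ we are done by Theorem \ref{thm:kernel}. Let $n=2m$. By the same theorem, it suffices to find $\xi\in\cP_n(4\pi m)$ with $\chi_\xi=\chi_M$. Let $N$ be the least positive integer with $N^2>m\rho$, and let
\[
Q=\{c\in S:|v_j(c)|\le N\text{ for all }j\}.
\]

\emph{Step 1: the values on $Q$.} There is $\delta>0$ such that $(1+2\delta)\cB$ and $\cB$ contain the same points of $\Lambda$. Rational directions are dense, so there is a finite set $W\subset\Lambda^*\smallsetminus\{0\}$ such that the polytope $\{v\le(1+\delta)\rho(v)\text{ for all }v\in W\}$ is contained in $(1+2\delta)\cB$. Thus for each $c\in\Lambda\smallsetminus\cB$ there is $v\in W$ with $v(c)>(1+\delta)\rho(v)$. The choices of $\delta$ and $W$ do not depend on $m$ or $M$.

Put $d=rN$ and $p=m-d$. Since $N=O(\sqrt m)$, for large $m$ we have
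\begin{equation}\label{eq:large}
(1+\delta)p>m,\qquad v(c)\le p+1\quad\text{for all }v\in W,\ c\in Q.
\end{equation}
Let $c\in Q\smallsetminus\cB$; in particular $c\ne-c$. Choose $v\in W$ as above and put $\ell=v(c)$. Let $u$ be the product of the Lagrange interpolation polynomials in the $r$ coordinates which equals $1$ at $c$ and $0$ at the other points of $Q$. It has degree at most $d$. It is integer-valued on $S$, because in each coordinate the nodes are consecutive points of $\epsilon_j+2\bZ$. Let $D$ be the manifold of dimension $2d$ given by Lemma \ref{lem:divisor}, and put $X_c=F_{p,\ell}(v)\times D$.

By Lemma \ref{lem:fermat}, the polynomial $\chi_{X_c}$ equals $1$ at $c$, equals $(-1)^m$ at $-c$, and vanishes on the rest of $Q$. By \eqref{eq:large} we have $p\ell>m\rho(v)$, so $[X_c]\in\cP_n(4\pi m)$ by Lemma \ref{lem:product}. By hypothesis, $\chi_M$ vanishes on $Q\cap\cB$. Hence
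\[
f=\chi_M-\sum\chi_M(c)\,\chi_{X_c}\in\cA_m
\]
vanishes on all of $Q$, where the sum contains one point from each pair $\pm c$ in $Q\smallsetminus\cB$.

\emph{Step 2: the remainder.} Let $I_j$ be the operator of Lagrange interpolation in the $j$th coordinate, with nodes $\{k\equiv\epsilon_j\bmod2:|k|\le N\}$. It does not raise the total degree, since it replaces each power of $v_j$ by a remainder of no larger degree. It preserves parity because the nodes are symmetric, and integrality because they are consecutive. So $I_j$ maps $\cA_m$ to itself. As $f$ vanishes on $Q$, we have $I_r\cdots I_1f=0$. Therefore
\[
f=\sum_{j=1}^rf_j,\qquad f_j=(1-I_j)I_{j-1}\cdots I_1f\in\cA_m .
\]
The polynomial $f_j$ vanishes at the points of $S$ with $|v_j|\le N$. Apply Lemma \ref{lem:slab} with the least $\ell>N$ of parity $\epsilon_j$. Since $\ell(\ell-1)>N^2>m\rho$, the polynomial $f_j$ is the index polynomial of a class in $\cP_n(4\pi m)$. Together with Step 1, this produces the required class $\xi$. \qed

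\section{A surgery theorem with comass bounds}\label{sec:surgery}

We follow the construction of Gromov and Lawson \cite{GL}, as presented in \cite[\S3]{RS}. That it preserves an arbitrary lower bound on the scalar curvature is known; see for instance \cite{BD}. A version for the pointwise condition \eqref{eq:gpsc} is \cite[Theorem 4.2]{BR1}. We need in addition a uniform bound on the comass.

\begin{theorem}[Surgery theorem]\label{thm:surgery}
Let $X$ be a $\kappa$-positive $\Lambda$-manifold. Let $X'$ be obtained from $X$ by a surgery of codimension $q\ge3$, with a $T$-bundle that extends that of $X$ over the trace. Then $X'$ is $\kappa$-positive.
\end{theorem}

\begin{proof}
Let $\Sigma\cong S^k$ be the surgery sphere, let $\tau$ be the distance to $\Sigma$, and let $U_\delta=\{\tau\le\delta\}$.

\emph{The neck.} Consider a curve $(\tau(s),t(s))$ with $\tau'=-\cos\theta$ and $t'=\sin\theta$, where $\theta$ increases from $0$ to $\pi/2$ and $t=0$ initially. It defines a hypersurface $\widehat X\subset X\times\bR$, which agrees with $X\times\{0\}$ away from $\Sigma$. The tube $\partial U_\tau$ has $q-1$ principal curvatures $1/\tau+O(1)$, and the others are bounded. Since $(q-1)(q-2)\ge2$, the Gauss equation gives constants $\tau_0,C>0$ such that
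\[
\Scal_{\widehat X}\ge\Scal_X+\frac{\sin\theta}{\tau}\Big(\frac{\sin\theta}{\tau}-C\theta'\Big)\qquad\text{for }\tau\le\tau_0 .
\]
First bend the curve very slightly, in the region $\tau_0/2\le\tau\le\tau_0$, to an angle $\theta_0>0$. This preserves the strict inequality $\Scal>\kappa$. After that, nothing is lost as long as $0\le\theta'\le\sin\theta/(C\tau)$. Along the solution of $\theta'=\sin\theta/(2C\tau)$, the quantity $\tau^{1/(2C)}\sin\theta$ is constant, so $\theta$ reaches $\pi/2$ at a positive radius. By first following a straight segment, we can make this radius as small as we like. After smoothing $\theta'$, we obtain $\widehat X$ with $\Scal>\kappa$ and with a cylindrical end $\partial U_\delta\times[t_0,\infty)$, where $\delta$ is arbitrarily small.

\emph{The connection.} The projection $\widehat X\to X$ is $1$-Lipschitz. So the pulled-back connection still satisfies $|\omega_a|<1$ for $a\in\cB$. The $T$-bundle is trivial over the handle, and this gives a trivialization over $U_{\tau_0}$, for small $\tau_0$. The bundle on $X'$ is obtained by using it to glue in the trivial bundle over $D^{k+1}\times S^{q-1}$. In this trivialization the connection is given by $1$-forms $\beta_a$, linear in $a$, with $d\beta_a=\omega_a$.

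On the cylindrical end, replace $\beta_a$ by $\psi(t)\beta_a$, where $\psi$ decreases from $1$ to $0$. The new Chern forms satisfy
\[
|\psi\,\omega_a+\psi'\,dt\wedge\beta_a|\le|\omega_a|+|\psi'|\,|\beta_a| .
\]
Since $\cB$ and $\partial U_\delta$ are compact, this is less than $1$ for all $a\in\cB$ if $\psi$ varies slowly enough. Far out on the end, the connection is now the trivial one.

\emph{The cap.} As $\delta\to0$, the metric on $\partial U_\delta\cong S^k\times S^{q-1}$ can be joined to a product of round metrics, with second factor of radius $\delta$, through metrics whose scalar curvature is at least a fixed positive multiple of $\delta^{-2}$ \cite{GL,RS}. For small $\delta$ this exceeds $\kappa$. Traversing the path slowly gives a cylinder with $\Scal>\kappa$. We close it with a product metric on $D^{k+1}\times S^{q-1}$ having $\Scal>\kappa$, and extend the connection trivially.
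\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bordism}]
Let $Z$ be a bordism from $M$ to a $\kappa$-positive manifold $X$. The classifying space $B$ of the structure is $B\mathrm{Spin}\times BT$ or $B\SO\times BT$. It is simply connected, and tightness says that $\pi_2(M)\to\pi_2(B)$ is onto.

Since $\dim Z\ge6$, surgeries in the interior of $Z$ make it connected and simply connected. A $2$-sphere in the kernel of $\pi_2(Z)\to\pi_2(B)$ can be embedded and has trivial normal bundle, and the structure extends over a surgery on it. After finitely many such surgeries, $\pi_2(Z)\to\pi_2(B)$ is an isomorphism. Then $\pi_2(M)\to\pi_2(Z)$ is onto, so the pair $(Z,M)$ is $2$-connected.

By \cite[Theorem 3]{Wa}, $Z$ is built from $M\times[0,1]$ by attaching handles of index at least $3$. Read from the other end, this says that $M$ is obtained from $X$ by surgeries of codimension at least $3$, and possibly by adding disjoint spheres. The $T$-bundle extends over all the traces. Small round spheres are $\kappa$-positive, so Theorem \ref{thm:surgery} completes the proof.
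\end{proof}

\section{$\HP^2$-bundles}\label{sec:HP2}

We use the following three results.
\begin{enumerate}
\item[(a)] A spin bordism class with $\alpha=0$ has a psc representative \cite{St1}.
\item[(b)] Let $Y$ be a space. Every element in the kernel of $\Omega^{\spin}_*(Y)\to ko_*(Y)$ has an odd multiple represented by a composite $E\to N\to Y$, where $N$ is a closed spin manifold and $E\to N$ is an $\HP^2$-bundle with structure group $\mathrm{PSp}(3)$ \cite[Theorem B]{St2}.
\item[(c)] Localized at $2$, the spectrum $ko\wedge\CP^\infty$ is equivalent to $\bigvee_{i\ge0}\Sigma^{4i+2}ku$; see \cite[\S5]{BR1} and the references there.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
Let $\Th$ be the Thom space of the line bundle $L_{c_0}\to BT$. Taking the transverse preimage of the zero section gives an isomorphism
\[
\widetilde\Omega^{\spin}_{n+2}(\Th)\cong\Omega_n(\Lambda,c_0)
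\]
of $\Omega^{\spin}_*$-modules. We show that $\cP_n(\kappa)$ contains both $2^b\xi$ for some $b$ and an odd multiple of $\xi$. Since it is a subgroup, it then contains $\xi$.

\emph{Away from $2$.} The homology of $BT$ is free and concentrated in even degrees, and so is $\Omega^{\spin}_*[\frac12]$. Hence the Atiyah--Hirzebruch spectral sequence collapses. It follows that $\Omega_*(\Lambda,c_0)[\frac12]$ is a free $\Omega^{\spin}_*[\frac12]$-module on classes $e_I$ whose fundamental classes form a basis of $H_*(BT;\bZ[\frac12])$. Multiplying by powers of $2$, we may take the $e_I$ to be represented by manifolds. If $e_I$ has dimension $2d$, the leading term of $\chi_{e_I}$ is
\[
a\mapsto\langle\varphi(a)^d,[e_I]\rangle/(2^d\,d!).
\]
These leading terms form a basis of the polynomials on $\Lambda_\bR$, so the $\chi_{e_I}$ are linearly independent.

For some $b$ we can write
\begin{equation}\label{eq:odd}
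2^b\xi=\sum_I[N_I]\,e_I,\qquad[N_I]\in\Omega^{\spin}_*.
\end{equation}
Then $0=2^b\chi_\xi=\sum_I\Ahat(N_I)\chi_{e_I}$, so every $\Ahat(N_I)$ vanishes. Increasing $b$ by one, we may assume that $\alpha(N_I)=0$. By (a) we may take each $N_I$ to have a psc-metric. Enlarge the factor $e_I$ until its forms have comass less than $1$, and then shrink $N_I$. This shows that $2^b\xi\in\cP_n(\kappa)$.

\emph{At the prime $2$.} Let $\bar\xi\in\widetilde{ko}_{n+2}(\Th)$ be the image of $\xi$. The map to $ko$-homology is a module map over $\alpha$, so $2^b\bar\xi=0$ by \eqref{eq:odd}.

If $c_0$ is primitive, then $\Th\simeq\CP^\infty\wedge BT'_+$ for a torus $T'$ of rank $r-1$. If $c_0=0$, then $\Th\simeq\Sigma^2BT_+$, which is stably a wedge of $S^2$ and double suspensions of smash powers of $\CP^\infty$. By (c), the $2$-local $ko$-homology of $\CP^\infty\wedge Y$ is torsion-free whenever $Y$ has only even-dimensional cells. So all $2$-primary torsion in $\widetilde{ko}_{n+2}(\Th)$ lies in the summand $ko_n$ coming from $S^2$, which occurs only for $c_0=0$. The component of $\bar\xi$ in this summand is $\alpha(\xi)=0$. Hence $\bar\xi=0$.

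By (b), an odd multiple of $\xi$ is represented by a composite $E\to N\to\Th$. Make $N\to\Th$ transverse to the zero section, and let $N_0$ be its preimage. The corresponding class in $\Omega_n(\Lambda,c_0)$ is represented by the $\HP^2$-bundle $E|_{N_0}\to N_0$, with the $T$-bundle pulled back from $N_0$.

Choose a connection on the $T$-bundle over $N_0$, and a metric on $N_0$ so large that $|\omega_a|<1$ for all $a\in\cB$. Give $E|_{N_0}$ a submersion metric whose fibers are totally geodesic copies of the symmetric space $\HP^2$. The pulled-back forms have the same comass, whatever the size of the fibers. As the fibers shrink, the scalar curvature tends uniformly to infinity. So this odd multiple of $\xi$ lies in $\cP_n(\kappa)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGP} C.~Arezzo, A.~Ghigi and G.~P.~Pirola, \emph{Symmetries, quotients and K\"ahler--Einstein metrics}, J. reine angew. Math. \textbf{591} (2006), 177--200.

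\bibitem{BD} C.~B\"ar and M.~Dahl, \emph{Small eigenvalues of the conformal Laplacian}, Geom. Funct. Anal. \textbf{13} (2003), 483--508.

\bibitem{BR1} B.~Botvinnik and J.~Rosenberg, \emph{Positive scalar curvature on manifolds with fibered singularities}, J. reine angew. Math. \textbf{803} (2023), 103--136. References are to the corrected version, arXiv:1808.06007.

\bibitem{BR2} B.~Botvinnik and J.~Rosenberg, \emph{Generalized positive scalar curvature on spin$^c$ manifolds}, Ann. Global Anal. Geom. \textbf{66} (2024).

\bibitem{BBEN} H.~Bray, S.~Brendle, M.~Eichmair and A.~Neves, \emph{Area-minimizing projective planes in $3$-manifolds}, Comm. Pure Appl. Math. \textbf{63} (2010), 1237--1247; H.~Bray, S.~Brendle and A.~Neves, \emph{Rigidity of area-minimizing two-spheres in three-manifolds}, Comm. Anal. Geom. \textbf{18} (2010), 821--830.

\bibitem{Ca} J.~W.~S.~Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

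\bibitem{CF} P.~E.~Conner and E.~E.~Floyd, \emph{Differentiable periodic maps}, Springer, 1964.

\bibitem{Fe} H.~Federer, \emph{Real flat chains, cochains and variational problems}, Indiana Univ. Math. J. \textbf{24} (1974), 351--407.

\bibitem{Gr} M.~Gromov, \emph{Four lectures on scalar curvature}, Perspectives in scalar curvature, Vol.~1, World Scientific, 2023.

\bibitem{GL} M.~Gromov and H.~B.~Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. (2) \textbf{111} (1980), 423--434.

\bibitem{Hi} N.~Hitchin, \emph{Harmonic spinors}, Adv. Math. \textbf{14} (1974), 1--55.

\bibitem{HH} G.~H\"ohn and P.~H\"ohn, \emph{The kernel of the $\hat A$-genus in rational spin bordism is generated by Ricci-positive manifolds}, arXiv:2606.19505.

\bibitem{KO} S.~Kobayashi and T.~Ochiai, \emph{Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. \textbf{13} (1973), 31--47.

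\bibitem{KM} P.~B.~Kronheimer and T.~S.~Mrowka, \emph{Scalar curvature and the Thurston norm}, Math. Res. Lett. \textbf{4} (1997), 931--937.

\bibitem{LM} H.~B.~Lawson and M.-L.~Michelsohn, \emph{Spin geometry}, Princeton Univ. Press, 1989.

\bibitem{RS} J.~Rosenberg and S.~Stolz, \emph{Metrics of positive scalar curvature and connections with surgery}, Surveys on surgery theory, Vol.~2, Princeton Univ. Press, 2001, 353--386.

\bibitem{St1} S.~Stolz, \emph{Simply connected manifolds of positive scalar curvature}, Ann. of Math. (2) \textbf{136} (1992), 511--540.

\bibitem{St2} S.~Stolz, \emph{Splitting certain $M$Spin-module spectra}, Topology \textbf{33} (1994), 159--180.

\bibitem{Ti} G.~Tian, \emph{Canonical metrics in K\"ahler geometry}, Birkh\"auser, 2000.

\bibitem{Ts} R.~Tsiamis, \emph{Sharp systolic inequalities for K\"ahler manifolds}, arXiv:2605.20178.

\bibitem{Wa} C.~T.~C.~Wall, \emph{Geometrical connectivity I}, J. London Math. Soc. (2) \textbf{3} (1971), 597--604.

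\bibitem{Zh} J.~Zhu, \emph{Rigidity of area-minimizing $2$-spheres in $n$-manifolds with positive scalar curvature}, Proc. Amer. Math. Soc. \textbf{148} (2020), 3479--3489.

\end{thebibliography}

\end{document}
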